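\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\bw}{\bar w}
\newcommand{\bG}{\bar G}
\title[Velocity of branching-selection particle systems]{The velocity of branching-selection particle systems on the line up to order $(\log N)^{-3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the system of $N$ particles on $\R$ in which each particle has two children, displaced by independent random walk steps, and only the $N$ rightmost children survive. J.~B\'erard and J.-B.~Gou\'er\'e proved that the gap between its velocity and the limiting velocity is equivalent to $\chi(\log N)^{-2}$. Under the same assumptions, we prove that this gap equals $\chi(\log N+3\log\log N+c+o(1))^{-2}$, and we identify the constant $c$, for both lattice and non-lattice steps. This establishes the $\log\log N$ correction predicted by Brunet, Derrida, Mueller and Munier, and gives the next term. The proof compares the system, over time blocks of length $(\log N)^{5/2}$, with a branching random walk killed outside a strip.
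\end{abstract}

\maketitle

\section{Introduction}

\subsection{Brunet-Derrida behavior beyond the leading order}

Brunet and Derrida \cite{BD} predicted that a front of F-KPP type made of $N$ particles is slower than its infinite-population limit by an amount of order $(\log N)^{-2}$. For branching-selection systems this was proved by B\'erard and Gou\'er\'e \cite{BG}, using the survival estimates of Gantert, Hu and Shi \cite{GHS}. Mallein \cite{Mal} extended the result to general reproduction laws.

A finer prediction was made by Brunet, Derrida, Mueller and Munier \cite{BDMM}. Rare particles that get far ahead of the others should speed up the front, with the effect that $\log N$ is replaced by $\log N+3\log\log N$ in the formula for the velocity.

Several rigorous results support this. For the noisy F-KPP equation, Mueller, Mytnik and Quastel \cite{MMQ} obtained the velocity with an error $O(\log\log N/(\log N)^3)$, which is the size of the predicted term. Berestycki, Berestycki and Schweinsberg \cite{BBS} showed that $\log N+3\log\log N$ is the relevant length for branching Brownian motion with absorption. The closest result is that of Maillard \cite{Mai} on branching Brownian motion with selection of $N$ particles. Started from a specific initial law and recentered at the predicted velocity, this system converges to a L\'evy process on the time scale $(\log N)^3$. As Maillard points out, this does not determine the asymptotic velocity, for which time goes to infinity first. To our knowledge, the correction to the asymptotic velocity has not been proved for the model below or for its Brownian counterpart.

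\subsection{Main result}\label{ss:main}

We use the model of \cite{BG}. At each time step, each of $N$ particles on $\R$ is replaced by two children, whose displacements are independent with law $p$. Then the $N$ rightmost children are kept. With $\Lambda(t):=\log\int e^{tx}\,dp(x)$, the assumptions are:
\begin{itemize}
\item[(A1)] $\Lambda(-t)<\infty$ for some $t>0$;
\item[(A2)] $\zeta:=\sup\{t\ge0;\ \Lambda(t)<\infty\}>0$;
\item[(A3)] $t^*\Lambda'(t^*)-\Lambda(t^*)=\log2$ for some $t^*\in(0,\zeta)$.
\end{itemize}
Set $v(p):=\Lambda'(t^*)$ and $\chi(p):=\frac{\pi^2}{2}t^*\Lambda''(t^*)$. By \cite[Proposition 2]{BG}, the position of the rightmost particle at time $n$, divided by $n$, converges a.s.\ and in $L^1$ to a constant $v_N(p)$, which does not depend on the initial population. The main theorem of \cite{BG} states that $v(p)-v_N(p)\sim\chi(p)(\log N)^{-2}$.

Our constant is built from three objects. Let $\xi$ be distributed as $t^*(x-v(p))$ under $p(dx)$, so that $2\E e^{\xi}=1$ and $\E\xi e^\xi=0$.

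\emph{Ladder heights.} Let $(S_n)$ be the random walk from $0$ with step law $2e^x\P(\xi\in dx)$. Its steps are centered, have variance $\sigma^2=(t^*)^2\Lambda''(t^*)$, and have exponential tails. Let $H$ be its first value in $(0,\infty)$, and let $-H'$ be its first value in $(-\infty,0]$ at a time $n\geq1$. Set
\[
\rho:=\frac{\E H}{1-\E e^{-H}},\qquad \Gamma:=\frac{\E[H'^2]}{2\,\E H'}.
\]

\emph{The derivative martingale.} Consider the binary branching random walk with steps $\xi$, started at $0$, without selection. Let $D\ge0$ be the a.s.\ limit of $-\sum xe^{x}$, the sum being over the positions $x$ in generation $n$ (see \cite{BK}). Set
\[
\varphi(y):=e^{-y}\,\E\big[1-\exp(-e^yD)\big],\qquad b:=\lim_{n\to\infty}\frac1n\int_{-n}^0(\varphi(y)+y)\,dy.
\]
The limit exists by Lemma~\ref{l:wave} below.

\emph{The span.} If $\xi$ is carried by some lattice $a+h\Z$, take $h>0$ maximal, and let $U$ have density proportional to $e^{-u}$ on $[0,h)$. Otherwise set $a=h=U=0$.

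Writing $\gamma$ for Euler's constant, define
\begin{equation}\label{e:const}
c_0:=b+\gamma+\Gamma+\E U,\qquad \kappa:=2\pi^2\rho\,\E e^U,\qquad c(p):=c_0-\log\kappa.
\end{equation}

\begin{theorem}\label{t:main}
Under (A1)--(A3), as $N\to\infty$,
\[
v(p)-v_N(p)=\frac{\chi(p)}{\big(\log N+3\log\log N+c(p)+o(1)\big)^2}.
\]
Equivalently,
\[
v_N(p)=v(p)-\frac{\chi(p)}{(\log N)^2}+\frac{6\chi(p)\log\log N}{(\log N)^3}+\frac{2\chi(p)c(p)+o(1)}{(\log N)^3}.
\]
\end{theorem}

\subsection{Credits}

The monotone coupling and the comparison with killed branching random walks come from \cite{BG}. The use of two barriers and of the weights $Y$ and $Z$ below comes from \cite{BBS}. Our two comparison processes are simplified relatives of the B$^\sharp$ and B$^\flat$ processes of \cite{Mai}. Matching a sine function with a travelling wave goes back to \cite{BD}, and rigorous arguments in this spirit appear in \cite{MMQ,BG2}. Lemma~\ref{l:wave} uses the ladder method of Durrett and Liggett \cite{DL}; in the non-arithmetic case, the convergence of $\varphi(y)+y$ is contained in the work of Buraczewski, Iksanov and Mallein \cite{BIM}. The second step in the proof of Lemma~\ref{l:limit} is a conditioned local limit theorem of the type proved by Caravenna \cite{Car}.

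What gives access to infinite times is the choice of time blocks. They are much longer than the relaxation time $(\log N)^2$, and much shorter than the time $(\log N)^3$ between large jumps. We can then keep a straight barrier during each block, compute the mean displacement, and restart at negligible cost.

\subsection{Organization of the paper}

Section~\ref{s:not} fixes notations and Section~\ref{s:elem} collects elementary facts. Section~\ref{s:rw} deals with a random walk in a strip, and Section~\ref{s:brw} with a branching random walk in a strip. The lower and upper bounds on $v(p)-v_N(p)$ are proved in Sections~\ref{s:lower} and~\ref{s:upper}. Section~\ref{s:disc} is an informal discussion.

\section{Notations and definitions}\label{s:not}

\subsection{Scales}

Let $L$ be a large real parameter, later chosen so that $N$ is close to $N_L:=\kappa e^LL^{-3}$. Set
\begin{gather*}
k:=100\log L,\qquad K:=L^{3/4},\qquad T_1:=\lfloor L^{9/4}\rfloor,\qquad T:=\lfloor L^{5/2}\rfloor,\\
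\mu:=\frac{\pi^2\sigma^2}{2L^2},\qquad \tau:=\frac{\pi^2\sigma^2T}{L^3}\asymp L^{-1/2}.
\end{gather*}
Asymptotic notation refers to $L\to\infty$, and inequalities are claimed for large $L$. The positive constants $C$ and $\delta$ may change from line to line, and depend only on $p$ and on quantities declared fixed. Define
\[
\s(x):=\tfrac L\pi\sin\tfrac{\pi x}L,\qquad w:=\s\un_{[0,L]},\qquad w^\circ:=\s\un_{[2K,L-2K]},\qquad \bw:=w+L^{3/5}.
\]
The function $w$ is $1$-Lipschitz. Any fixed power of $k$ is $o(\tau\bw)$, uniformly on $\R$.

\subsection{Particle systems on $\R$}

We work in a moving frame: \emph{from now on, particles make steps distributed as $\xi+\mu$}. We write $(X_t)$ for the system with $N$ particles in this frame. Its velocity is
\begin{equation}\label{e:V}
V_N:=t^*(v_N(p)-v(p))+\mu.
\end{equation}

Populations are finite counting measures, and $\Theta_A\nu$ denotes $\nu$ translated by $A$. We write $\nu\prec\nu'$ if $\nu([x,\infty))\le\nu'([x,\infty))$ for all $x$. Set
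\[
Y(\nu):=\int e^{x-L}d\nu,\qquad Z(\nu):=\int e^{x-L}w\,d\nu,\qquad Z^\circ(\nu):=\int e^{x-L}w^\circ d\nu.
\]
A population is \emph{aligned} if $h=0$ or if it is carried by one coset of $h\Z$. Branching preserves this property. An aligned population is \emph{regular} if
\[
|Z(\nu)-1|\le1/L\quad\text{and}\quad Y(\nu)\le2L^{-3/5}.
\]
In that case $\int e^{x-L}\bw\,d\nu\le4$.

\subsection{Killed branching random walks}

For an interval $I$, define
\[
Q_If(x):=\un_I(x)\,e^\mu\,\E[(f\un_I)(x+S_1+\mu)],\qquad Q_I^0f:=f\un_I.
\]
If $(B_t)$ is the branching random walk started from one particle at $x$ and killed outside $I$, then
\begin{equation}\label{e:mto}
\E\int e^yf(y)\,dB_t(y)=e^xQ_I^tf(x).
\end{equation}
A \emph{strip} is an interval $I=[\alpha,\beta]$ with $|\alpha|\le k$ and $|\beta-L|\le k$. For a strip we write $Q=Q_I$, and $d(x):=1+\min(x-\alpha,\beta-x)$ on $I$, with $d:=0$ outside $I$. Note that $d\le C(w+k)$, and that $w\le k$ outside $I$.

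\section{Elementary properties}\label{s:elem}

\subsection{The particle system}

We use the coupling of \cite[Lemma 1]{BG}. If $\nu\prec\nu'$, and the $i$-th rightmost particles of both populations use the same two steps for each $i$, then the offspring populations are ordered in the same way. So are their $N$ rightmost parts.

Let $\Delta$ be the largest absolute value of the $2NT$ steps made by $X$ up to time $T$. If $N\asymp N_L$, then $\E\Delta^2\le CL^2$ by (A1) and (A2), and
\begin{equation}\label{e:crude}
\max X_0-T\Delta\le\min X_T\le\max X_T\le\max X_0+T\Delta.
\end{equation}
For the first inequality, note by induction that $X_t$ has at least $\min(2^t,N)$ particles in $[\max X_0-t\Delta,\infty)$.

\subsection{The walk $S$}

Let $\mathcal U$ be the renewal measure of $H$, including its atom at $0$. Set $R(y):=\E H\cdot\mathcal U([0,y])$ for $y\ge0$, and $R(y):=0$ for $y<0$. Then $\int_0^\infty e^{-y}R(y)\,dy=\rho$. For a bounded interval $J$, put $\lambda_J(z):=|J|$ if $h=0$, and $\lambda_J(z):=h\,\#(J\cap(z+h\Z))$ if $h>0$. We use the following classical facts.
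\begin{itemize}
\item[(F1)] For $y\geq 0$ and $n\geq1$, $\P(\max_{j\le n}\pm S_j\le y)\le C(1+y)n^{-1/2}$ \cite{Koz}. Also $\sup_z\P(S_n\in[z,z+1])\le Cn^{-1/2}$.
\item[(F2)] For fixed $y\ge0$, $\P(\max_{j\le n}S_j\le y)\sim R(y)\sqrt{2/(\pi\sigma^2n)}$. Given this event, $(-S_{\lfloor nr\rfloor}/(\sigma\sqrt n))_{r\le1}$ converges in law to the Brownian meander (\cite{Koz,Bol}, and \cite[Section 2]{Pain} for general $y$). The meander is the limit of Brownian motion conditioned to stay positive up to time $1$, as the starting point decreases to $0$ \cite{DIM}.
\item[(F3)] Uniformly in $z$, $\sqrt{2\pi\sigma^2n}\,\P(z+S_n\in J)=\lambda_J(z+na)e^{-z^2/(2\sigma^2n)}+o(1)$ as $n\to\infty$ (the local limit theorems of Gnedenko and Stone \cite{Sto}).
\end{itemize}

By duality, $\P(H'\ge z)=\int\mathcal U(du)\P(u+S_1\le-z)$ for $z>0$. Moreover $\E H\,\E H'=\sigma^2/2$; see \cite[Chapters XII and XVIII]{Fel}. Fubini's theorem then gives, for $F$ of at most linear growth,
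\begin{equation}\label{e:flux}
\int_0^\infty R(z)\,\E[F(z+S_1);z+S_1<0]\,dz=\frac{\sigma^2}{2\,\E H'}\,\E\int_0^{H'}F(-z)\,dz.
\end{equation}
Finally, we expand the characteristic function of $S_1$ at $\pi/L$. The choice of $\mu$ cancels the second-order term, so that for some constant $c_3$,
\begin{equation}\label{e:sine}
Q_\R\s(x)=\s(x)+c_3L^{-2}\cos(\pi x/L)+O(L^{-3}).
\end{equation}

\subsection{The travelling wave}

The variable $D$ has the law of $e^{\xi_1}D_1+e^{\xi_2}D_2$, where $\xi_1,\xi_2,D_1,D_2$ are independent copies of $\xi$ and $D$. With $P\varphi(y):=\E\varphi(y+S_1)$, this reads
\begin{equation}\label{e:wave}
\varphi=P\varphi-\tfrac14e^y(P\varphi)^2.
\end{equation}
It is known that $\E[D;D\le x]\sim\log x$ as $x\to\infty$ \cite[Theorem 2.1]{BIM}. Equivalently, $\varphi(y)\sim-y$ as $y\to-\infty$. Clearly $0<\varphi(y)\le e^{-y}$. Set $\psi(y):=\varphi(y)+y$.

\begin{lemma}\label{l:wave}
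The function $\psi$ is bounded on $(-\infty,0]$, and $\varphi',\varphi'',\varphi'''$ are bounded on $\R$. There is a $C^2$ function $\Pi$ such that $\psi-\Pi$ and $\psi'-\Pi'$ tend to $0$ at $-\infty$. If $S_1$ is carried by some $h'\Z$, with $h'>0$ maximal, then $\Pi$ is $h'$-periodic. Otherwise $\Pi$ is constant.
\end{lemma}

In particular $b$ is the mean value of $\Pi$. In the periodic case, $h>0$, and both $h$ and $H'$ belong to $h'\Z$.

\begin{proof}
The function $f:=P\varphi-\varphi$ satisfies $0\le f(y)\le Ce^{y/2}$, by \eqref{e:wave}. Let $\varsigma$ be the first time at which $S_n>0$. Optional stopping gives
\[
\varphi(y)=\E\varphi(y+S_{n\wedge\varsigma})-\E\sum_{j<n\wedge\varsigma}f(y+S_j).
\]
We have $\E[-S_n;\varsigma>n]=\E[H;\varsigma\le n]\to\E H$. Since $\varphi(y)\sim-y$, it follows that $\E[\varphi(y+S_n);\varsigma>n]\to\E H$. Therefore
\[
\psi(y)=\E\psi(y+H)-F(y),\qquad F(y):=\E\sum_{j<\varsigma}f(y+S_j)\le Ce^{y/2}.
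\]
The last bound holds because the occupation measure of $-S$ before $\varsigma$ is the renewal measure of $H'$.

On $(-\infty,0]$ this is a renewal equation for $\psi$. Its source term $\E[\psi(y+H);y+H>0]-F(y)$ is a.e.\ continuous and exponentially decaying. Hence $\psi$ is bounded there. By the key renewal theorem \cite[Chapter XI]{Fel}, $\psi$ converges at $-\infty$ if $H$ is non-arithmetic, and converges along each coset of its span otherwise. The variables $H$ and $S_1$ are arithmetic together, with the same span.

Now write $\varphi(y)=\E[Dg(e^yD)]$ with $g(s)=(1-e^{-s})/s$. For $1\le j\le3$,
\[
|(s\partial_s)^jg(s)|\le C\min(s,1/s)\le C(g(s)-g(2s)).
\]
So $|\varphi^{(j)}(y)|\le C(\varphi(y)-\varphi(y+\log2))\le C$. By the Arzel\`a--Ascoli theorem, the convergence of the translates of $\psi$ holds locally in $C^2$.
\end{proof}

\section{Results on the random walk in a strip}\label{s:rw}

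\subsection{Upper bounds}

\begin{lemma}\label{l:strip}
For any strip $I$, any $x\in\R$ and any $y\in I$:
\begin{itemize}
\item[(a)] $Q^t\un_{[y,y+1]}(x)\le Cd(x)d(y)(t\wedge L^2)^{-3/2}$ for $1\le t\le T$;
\item[(b)] $\sum_{t\le L^2}Q^t\un_{[y,y+1]}(x)\le Cd(y)$;
\item[(c)] $|Q^tw(x)-w(x)|\le Ck(1+\tau w(x))$ for $0\le t\le T$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\le2L^2$, the quantity $\mu t$ is bounded. Cut the path into three equal parts. The first part must not cross the boundary nearest to $x$. The last part, read backwards, must not cross the boundary nearest to $y$. Given these two parts, the middle increment must lie in a prescribed unit interval. So (F1) gives (a) for such $t$.

By the Markov property at the first visit to $[y,y+1]$, the sum in (b) is at most $C+C\sum_{t\geq1}\min(t^{-1/2},d(y)^2t^{-3/2})\le Cd(y)$.

Let $n:=\lfloor L^2\rfloor$ and $t\le n$. Apply optional stopping and \eqref{e:sine} to $e^{\mu j}\s(x+S_j+\mu j)$. At the exit from $I$, $|\s|$ is at most $k+\mu$ plus the largest absolute value of $n$ steps, whose mean is $O(\log L)$. Since $|\s-w|\le k$ on $I$, we obtain
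\begin{equation}\label{e:short}
|Q^tw-w|\le C_1k\qquad(t\le n).
\end{equation}
Also $Q^n1\le Cd/L\le C(w+k)/L$, by the case of (a) already proved. Thus $W:=w+2C_1k$ satisfies $Q^nW\le(1+Ck/L)W$. As $kT/L^3\to0$, it follows that $Q^tW\le CW$ for all $t\le T$. For $2n\le t\le T$, we get
\[
Q^t\un_{[y,y+1]}\le Cd(y)L^{-3}Q^nQ^{t-2n}W\le Cd(y)L^{-3}Q^nW\le Cd(y)L^{-3}d.
\]
This completes (a).

For (c), write $Q^tw-w=\sum_{j\le t/n}Q^{jn}(Q^{t_j}w-w)$ on $I$, with $t_j\le n$. By \eqref{e:short} and (a), the first term is $O(k)$ and each other term is $O(kd/L)$.
\end{proof}

Summing over unit intervals, we obtain the following, for $t,n\le T$ and $m\ge1$:
\begin{gather}
Q^t1\le C,\qquad Q^tw\le C(w+k),\qquad Q^t1\le Cd/L\ \text{ if }t\ge L^2,\label{e:one}\\
Q^T(w-w^\circ)\le CK^3L^{-3}d=o(\tau\bw),\label{e:edge}\\
\sum_{t\le n}Q^t\big(L^{-2}+e^{-\delta d}+m^{-2}\un_{\{d\le m\}}\big)\le C(1+nL^{-3}d).\label{e:green}
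\end{gather}
The right side of \eqref{e:green} is $O(\tau\bw)$ for $n=T$, and $o(\tau\bw)$ for $n=T_1$.

\subsection{Asymptotics}

When $h=0$, ``$h$-periodic'' means constant.

\begin{lemma}\label{l:limit}
The following hold uniformly on $\R$, and uniformly over strips with $\alpha\in[-h,0]$.

{\rm(i)} Let $G$ be bounded and continuous. Let $\Pi_0$ be continuous and $h$-periodic, with mean $m_0$. Then, uniformly over translates of $\Pi_0$,
\[
L^{-2}\sum_{t<T}Q^t[G(\cdot/L)+\Pi_0]=\frac{2\pi T}{L^3}\,w\int_0^1(G(r)+m_0)\sin(\pi r)\,dr+o(\tau\bw).
\]

{\rm(ii)} Let $f$ be locally Riemann integrable on $[0,\infty)$, with $|f(z)|\le Ce^{-\delta z}$. Then
\[
\sum_{t<T}Q^t[f(\cdot-\alpha)]=\frac{2\pi^2T}{L^3}\,w\int_0^\infty fR+o(\tau\bw).
\]

{\rm(iii)} Uniformly for $T_1\le t\le T$, $\ \E\,Q^t_{[-U,\beta]}[e^{-\cdot}]=\kappa L^{-3}(w+o(\bw))$.
\end{lemma}

\begin{proof}
Let $\mathsf p_s(r,r')=2\sum_{j\ge1}e^{-j^2\pi^2\sigma^2s/2}\sin(j\pi r)\sin(j\pi r')$ be the kernel of Brownian motion with variance $\sigma^2$ killed outside $(0,1)$.

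\emph{Step 1: slowly varying functions.} Fix $s>0$ and put $n=\lfloor sL^2\rfloor$. By Donsker's theorem,
\[
Q^n[G(\cdot/L)](x)=e^{\pi^2\sigma^2s/2}\int_0^1\mathsf p_s(x/L,r)G(r)\,dr+o(1),
\]
uniformly in $x\in I$. Given $\epsilon>0$, we may choose $s$ so large that the right side is within $\epsilon$ of $\frac{2\pi}Lw(x)\int_0^1G(r)\sin(\pi r)\,dr$. Now apply $Q^{t-n}$, and use Lemma~\ref{l:strip}(c) and \eqref{e:one}. Since $\epsilon$ is arbitrary,
\begin{equation}\label{e:macro}
Q^t[G(\cdot/L)]=\frac{2\pi}Lw\int_0^1G(r)\sin(\pi r)\,dr+o(\bw/L)\qquad(T_1/2\le t\le T).
\end{equation}

An $h$-periodic factor comes out of $Q^t$ exactly:
\begin{equation}\label{e:phase}
Q^t[\Pi_0g](x)=\Pi_0(x+t(a+\mu))\,Q^tg(x).
\end{equation}
If $h>0$, then for each integer $j\ne0$ the distance from $j(a+\mu)/h$ to $\Z$ is at least $\delta_j\mu$ for large $L$. As $\mu T\to\infty$, Weyl's criterion shows that $(x+t(a+\mu))_{T_1\le t<T}$ is asymptotically equidistributed modulo $h$, uniformly in $x$. The terms $t<T_1$ are negligible by \eqref{e:green}. This proves (i).

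\emph{Step 2: a short interval near the barrier.} Fix $z\ge0$ and $\epsilon>0$, and let $J=[z,z+\epsilon)$. Fix $s>0$ so small that $\mu n\le\epsilon$, where $n=\lfloor sL^2\rfloor$. Let $\mathsf k_s(r):=\partial_1\mathsf p_s(0,r)$ on $[0,1]$, extended by $0$. For $m\le n$, put
\[
\mathcal E^\pm_m:=\{-L\mp3k\le S_j\le z\pm\epsilon\ \text{ for all }j\le m\}.
\]
Reversing time shows that $e^{-\mu n}Q^n\un_{\alpha+J}(x)$ lies between the two numbers
\[
q^\pm(x):=\P(\mathcal E_n^\pm,\ x+S_n+\mu n\in\alpha+J).
\]
We claim that, uniformly for $x/L$ in a compact subset of $(0,1)$,
\begin{equation}\label{e:llt}
L^2q^\pm(x)=R(z\pm\epsilon)\,\lambda_J(x-\alpha+n(a+\mu))\,\mathsf k_s(x/L)+o(1).
\end{equation}

To see this, fix a small $\epsilon'>0$ and let $m=\lfloor\epsilon'L^2\rfloor$. Replacing $\mathcal E^\pm_n$ by $\mathcal E^\pm_{n-m}$ changes $q^\pm(x)$ by at most $C\epsilon'L^{-2}$. Indeed, on the difference of the two events, three things happen. The first $n/3$ steps stay below $z+\epsilon$, which has probability $O(1/L)$. The last $m$ steps oscillate by at least $\delta L$, which has probability $O(\epsilon')$ by Kolmogorov's inequality. Given these, the remaining increment lies in a prescribed bounded interval, which has probability $O(1/L)$.

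By (F2), the measure $L\,\P(\mathcal E_{n-m}^\pm,-S_{n-m}/L\in dr)$ converges weakly to $R(z\pm\epsilon)\mathsf k_{s-\epsilon'}(r)\,dr$. Apply (F3) to the last $m$ steps. This gives \eqref{e:llt} for the modified event, with $\mathsf k_s$ replaced by the convolution of $\mathsf k_{s-\epsilon'}$ with the centered Gaussian density of variance $\sigma^2\epsilon'$. Letting $\epsilon'\to0$ proves the claim.

The resulting bounds on $L^2Q^n\un_{\alpha+J}$ extend uniformly to all of $I$. Indeed, this function is at most $Cd/L$ by Lemma~\ref{l:strip}(a), and $\mathsf k_s$ is continuous and vanishes at $0$ and $1$. Now apply $Q^{t-n}$, using \eqref{e:macro}, \eqref{e:phase} and $\int_0^1\mathsf k_s(r)\sin(\pi r)dr=\pi e^{-\pi^2\sigma^2s/2}$. For $T_1\le t\le T$, we find that $L^3Q^t\un_{\alpha+J}(x)$ lies between the two numbers
\begin{equation}\label{e:micro}
2\pi^2R(z\pm\epsilon)\,\lambda_J(x-\alpha+t(a+\mu))\,w(x)+o(\bw(x)).
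\end{equation}

\emph{Step 3: averaging.} In (ii), we may assume $f\ge0$. Bound $f$ above and below by step functions of mesh $\epsilon$ on $[0,1/\epsilon]$, and control the tail by Lemma~\ref{l:strip}(a). By equidistribution, the average over $t$ of the factor $\lambda_J$ in \eqref{e:micro} tends to $|J|$. Since $R$ is monotone, letting $\epsilon\to0$ gives (ii).

For (iii), write $e^{-x}=e^Uf(x+U)$ with $f(z)=e^{-z}$, and argue in the same way at a fixed time $t$. The average is now over $U$, whose law was chosen so that $\E[e^U\lambda_J(y+U)]=|J|\,\E e^U$ for every $y$.
\end{proof}

\section{Results on the branching random walk killed outside a strip}\label{s:brw}

Set $\beta_-:=L+\log\log L$ and $\beta_+:=L+k$.

\subsection{The Laplace transform}

Let $I=[\alpha,\beta]$ be a strip with $\beta\ge\beta_-$. Let $\theta\in[1/L,k]$, and put $\ell:=L-\log\theta$. For $(B_t)$ started from one particle at $x$ and killed outside $I$, define $G_t$ by
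\[
e^{x-\ell}G_t(x):=1-\E\exp(-\theta Z^\circ(B_t)).
\]
By \eqref{e:mto} and \eqref{e:one}, $0\le G_t\le Q^tw\le C(w+k)$.

\begin{lemma}\label{l:laplace}
Uniformly in all parameters,
\begin{equation}\label{e:lap1}
|G_T-w|\le C(1+|\alpha|+|\log\theta|)\,\tau\bw.
\end{equation}
For fixed $\theta>0$, uniformly on $\R$, in $\beta$, and in $\alpha\in[-h,0]$,
\begin{equation}\label{e:lap2}
G_T=w+\tau(\Gamma-\alpha+b-\log\theta)\,w+o(\tau\bw).
\end{equation}
\end{lemma}

\begin{proof}
Both statements are trivial outside $I$. Write $y:=x-\ell$ and $\mathcal N(u):=u-\frac14e^yu^2$. The branching property gives $G_{t+1}=\mathcal N(QG_t)$.

\emph{Step 1: an approximate fixed point.} Define
\[
\bG(x):=\varphi(y)+j(y),\qquad j(y):=(y-\s(y))\un_{\{y\le0\}}\le0.
\]
Thus $\bG(x)=\s(x+\log\theta)+\psi(y)$ for $y\le0$, and $\bG(x)=\varphi(y)$ for $y>0$. In particular $|\bG|\le CL$ on $\R$, and $|\bG-w|\le Ck$ on $I$.

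Moreover $\bG\ge0$ on $[L/2,\infty)$. For $y\ge-C$ this follows from $\varphi>0$ and $j=O(L^{-2})$. For $y<-C$ it follows from $-\s(y)\ge|y|/2\ge|\psi(y)|$. Hence
\begin{equation}\label{e:range}
-e^{-L/3}\le e^y\bG\le1\quad\text{on }\R.
\end{equation}
Finally $G_0=w^\circ+o(1)$, so \eqref{e:one} and \eqref{e:edge} give
\begin{equation}\label{e:init}
Q^T|G_0-\bG|=o(\tau\bw).
\end{equation}

\emph{Step 2: the residual.} First ignore the killing, and set $r_0:=\mathcal N(Q_\R\bG)-\bG$. By \eqref{e:wave}, $\mathcal N(Q_\R\varphi(y))=e^\mu\varphi(y+\mu)$. With $y_-:=\max(-y,0)$, we have
\[
|Q_\R j(y)|\le CL^{-2}(1+y_-)^3,\qquad e^yQ_\R(\varphi+|j|)(y)\le C\min\big(1,e^y(1+y_-)\big).
\]
Expanding the square in $\mathcal N$ therefore gives
\[
r_0=e^\mu\varphi(y+\mu)-\varphi(y)+Q_\R j(y)-j(y)+O(L^{-2}e^{-y_-/2}).
\]
For $y>0$ this is $O(L^{-2})$. For $y\le0$, replacing $j$ by $y\mapsto y-\s(y)$ on the whole line changes $Q_\R j(y)$ by $O(L^{-2}e^{\delta y})$. So \eqref{e:sine} and Lemma~\ref{l:wave} yield
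\begin{equation}\label{e:r0}
r_0=\mu(\psi+\psi')(y)-c_3L^{-2}\cos(\pi y/L)+O(L^{-3}+L^{-2}e^{\delta y})\qquad(y\le0).
\end{equation}
In particular $r_0=O(L^{-2})$ everywhere.

The true residual on $I$ is
\[
r:=\mathcal N(Q\bG)-\bG=r_0+\big[1-\tfrac14e^y(Q\bG+Q_\R\bG)\big](r_\alpha+r_\beta),
\]
where, with $x':=x+S_1+\mu$,
\[
r_\alpha(x):=-e^\mu\E[\bG(x');x'<\alpha],\qquad r_\beta(x):=-e^\mu\E[\bG(x');x'>\beta].
\]
The bracket is bounded by \eqref{e:range}, and it equals $1+O(Le^y)$. The exponential tails of $S_1$ give
\begin{equation}\label{e:rb}
\begin{split}
|r_\alpha(x)|&\le C(1+|\alpha|+|\log\theta|)e^{-\delta(x-\alpha)},\\
|r_\beta(x)|&\le C(1+|\log\theta|)e^{-\delta(\beta-x)}.
\end{split}
\end{equation}
For fixed $\theta$ we even have $r_\beta=o(e^{-\delta(\beta-x)})$, because $\beta-\ell\to\infty$.

\emph{Step 3: propagation.} On $I$,
\[
G_{t+1}-\bG=u_t\,Q(G_t-\bG)+r,\qquad u_t:=1-\tfrac14e^yQ(G_t+\bG).
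\]
For any $g$, the quantity $\frac12e^yQg(x)$ is an average of values of $e^{\cdot-\ell}g\un_I$. Hence $0\le u_t\le1+e^{-L/3}$, by \eqref{e:range}. On $I':=[\alpha,L-k]$ we also have $u_t\ge1-CkLe^{-k}$. So the kernels $\mathcal K_t:=(u_{T-1}Q)\cdots(u_{T-t}Q)$ satisfy
\begin{equation}\label{e:kernel}
(1-1/L)\,Q_{I'}^t\le\mathcal K_t\le(1+1/L)\,Q^t\qquad(t\le T).
\end{equation}
Iterating and using \eqref{e:init}, we get
\begin{equation}\label{e:duh}
G_T=w+\sum_{t<T}\mathcal K_tr+o(\tau\bw).
\end{equation}
Now \eqref{e:lap1} follows from \eqref{e:rb}, \eqref{e:kernel} and \eqref{e:green}.

\emph{Step 4: the constant.} Fix $\theta$ and let $\alpha\in[-h,0]$. By \eqref{e:green}, we may replace $r$ by $r_0+r_\alpha$ in \eqref{e:duh}. This function is bounded by $r^*:=C(L^{-2}+e^{-\delta(x-\alpha)})$. By Lemma~\ref{l:limit}(i)--(ii), the sums $\sum_{t<T}Q^tr^*$ and $\sum_{t<T}Q_{I'}^tr^*$ agree up to $o(\tau\bw)$. So \eqref{e:kernel} allows us to replace $\mathcal K_t$ by $Q^t$.

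By \eqref{e:r0} and Lemma~\ref{l:wave}, uniformly on $I'$,
\[
L^2r_0(x)=\tfrac{\pi^2\sigma^2}2(\Pi+\Pi')(x-\ell)+c_3\cos(\pi x/L)+o(1).
\]
The region $I\setminus I'$ contributes $O(k^2L^{-2}\tau\bw)$, by \eqref{e:green}. The function $\Pi+\Pi'$ has mean $b$, and $\int_0^1\cos(\pi r)\sin(\pi r)dr=0$. So Lemma~\ref{l:limit}(i) gives
\begin{equation}\label{e:bulk}
\sum_{t<T}Q^tr_0=2b\tau w+o(\tau\bw).
\end{equation}

Next put $z=x-\alpha$ and $F(u):=-(u+\alpha+\log\theta)-\Pi(u+\alpha-\ell)$. For any fixed $\epsilon>0$,
\[
r_\alpha(x)=\E[F(z+S_1);z+S_1<0]+o(e^{-\delta z})+O\big(\P(-\epsilon\le z+S_1<0)\big),
\]
where the last constant does not depend on $\epsilon$. By Lemma~\ref{l:limit}(ii) and \eqref{e:flux}, the last term contributes $O(\epsilon\tau\bw)$ to $\sum_{t<T}Q^tr_\alpha$. The first term depends on $\alpha$ and $\ell$, but ranges over a totally bounded set for the norm $\sup_ze^{\delta z}|f(z)|$. So by \eqref{e:green}, Lemma~\ref{l:limit}(ii) applies to it uniformly. Since $\Pi$ is constant or $H'$ is a multiple of its period, $\int_0^{H'}\Pi(\alpha-\ell-z)\,dz=bH'$. Thus \eqref{e:flux} gives
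\[
\sum_{t<T}Q^tr_\alpha=\tau(\Gamma-\alpha-\log\theta-b)\,w+o(\tau\bw).
\]
Adding \eqref{e:bulk} proves \eqref{e:lap2}.
\end{proof}

\subsection{Evolution of a regular population}

Given a population $\nu$, attach to each particle an independent copy of $U$, called its \emph{mark}, which its descendants inherit. Let $(B_t^\beta)$ be the branching random walk started from $\nu$, in which a particle with mark $U$ is killed outside $[-U,\beta]$. Let $(\tilde B_t^\beta)$ be the subpopulation obtained by killing outside $[k,\beta]$. Killing also applies at time $0$.

\begin{prop}\label{p:log}
Uniformly over regular $\nu$ and $\beta\in\{\beta_-,\beta_+\}$,
\[
\E\log\big(Z^\circ(B_T^\beta)\vee\tfrac12\big)=(c_0+o(1))\tau,\qquad \P\big(Z^\circ(\tilde B_T^\beta)\le\tfrac12\big)\le e^{-k/3}.
\]
\end{prop}

\begin{proof}
Write $\mathcal Z:=Z^\circ(B_T^\beta)$. We have $\E e^{-\theta\mathcal Z}=\prod_i(1-g_i)$, where $g_i=\theta e^{x_i-L}\E G_T(x_i)$. Here the $x_i$ are the particles of $\nu$, and the last expectation is over $\alpha=-U$.

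Since $e^{x_i-L}\le2L^{-3/5}$ and $w(x_i)\le L-x_i$, we have $g_i\le C\theta kL^{-3/5}=o(\tau)$, uniformly for $\theta\in[1/L,k]$. Lemma~\ref{l:laplace} and regularity then give
\[
-\log\E e^{-\theta\mathcal Z}=\theta(1+\tau\epsilon_L(\theta)),\qquad|\epsilon_L(\theta)|\le C(1+|\log\theta|),
\]
and $\epsilon_L(\theta)\to\Gamma+\E U+b-\log\theta$ for each fixed $\theta$.

The same computation with $\alpha=k$ and $\theta=k$ gives $\E\exp(-kZ^\circ(\tilde B_T^\beta))=e^{-k(1+o(1))}$. Markov's inequality yields the second claim. It also gives $\P(\mathcal Z\le\frac12)\le e^{-k/3}$.

Now use
\[
\log z=\int_0^\infty(e^{-\theta}-e^{-\theta z})\frac{d\theta}\theta
\]
with $z=\mathcal Z\vee\frac12$, and take expectations. The range $\theta<1/L$ contributes $O(1/L)$, as $\E\mathcal Z\le C$. The range $\theta>k$ contributes $O(e^{-k/2})$. On $[1/L,k]$, replacing $z$ by $\mathcal Z$ costs $O(ke^{-k/3})$. What remains is
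\[
\int_{1/L}^ke^{-\theta}\big(1-e^{-\theta\tau\epsilon_L(\theta)}\big)\frac{d\theta}\theta=\tau\int_0^\infty e^{-\theta}(\Gamma+\E U+b-\log\theta)\,d\theta+o(\tau),
\]
by dominated convergence. The last integral equals $c_0$.
\end{proof}

Let $M_t$ be the number of particles of $B_t^{\beta_-}$, and let $M'_t:=\int e^{3x/4}dB_t^{\beta_-}(x)$.

\begin{prop}\label{p:count}
Uniformly over regular $\nu$ and $T_1\le t\le T$,
\[
\E M_t=(1+o(1))N_L,\qquad \operatorname{Var}M_t\le L^{-1/3}N_L^2,\qquad\E[M_t'^2]\le CN_L^2.
\]
\end{prop}

\begin{proof}
The first claim follows from \eqref{e:mto} and Lemma~\ref{l:limit}(iii). Lemma~\ref{l:strip}(a) gives $\E M_t'\le CN_L$. It remains to bound the two variances.

Let $s\in\{0,3/4\}$ and $\beta=\beta_-$, and fix a mark. Put $f_i:=Q^i[e^{(s-1)\cdot}]\le C$. For $y\ge L/2$ and all $i\le T$,
\[
f_i(y)\le Ck^3L^{-3}d(y).
\]
For $i\ge L^2/k^2$ this follows from Lemma~\ref{l:strip}(a). For smaller $i$ it follows from $f_i(y)\le Ce^{-L/16}+C\P(S_i\le-L/4)\le Ce^{-\delta k^2}$. Consequently, on $I$,
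\[
e^yf_i(y)^2\le Ce^{L/2}+Ck^6L^{-6}e^{\beta}e^{-d(y)/2}.
\]
Let $\Sigma$ be the sum of $e^{sy}$ over the positions $y$ of the time-$t$ descendants of a particle at $x$. Sorting pairs by their last common ancestor and using \eqref{e:green}, we get
\begin{align*}
\E\Sigma^2&=e^xQ^t[e^{(2s-1)\cdot}](x)+\tfrac12e^x\sum_{j<t}Q^j[e^{\cdot}f_{t-j}^2](x)\\
&\le Ce^x\big(Te^{\beta/2}+k^6L^{-6}e^\beta\tau\bw(x)\big).
\end{align*}
The families of distinct initial particles, marks included, are independent. Summing over $\nu$ bounds each variance by $Ck^7\tau e^{2L}L^{-6}\le L^{-1/3}N_L^2$.
\end{proof}

\section{The lower bound}\label{s:lower}

Here we bound $v(p)-v_N(p)$ from below. Fix $\eta>0$, and choose $L$ so that $N_L=e^{\eta}N$. Let $\mathcal G$ be the set of aligned populations $\nu$ with
\[
Z(\nu)+L^{1/4}Y(\nu)\le1.
\]
Such populations lie in $(-\infty,L]$, and $N\delta_0\in\mathcal G$.

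\begin{prop}\label{p:lower}
Let $X_0\prec\nu$ with $\nu\in\mathcal G$. On an enlarged probability space, there are a random $\nu'\in\mathcal G$ and a random real $A$ such that $X_T\prec\Theta_A\nu'$ and $\E A\le(c_0+o(1))\tau$, uniformly in $X_0$ and $\nu$.
\end{prop}

\begin{proof}
If $Y(\nu)\le L^{-3/5}$, add particles near $L/2$, preserving alignment, until $Z(\nu)\ge1-1/L$. This makes $\nu$ regular. So we may assume that we are in one of two cases:
\begin{itemize}
\item[(I)] $\nu$ is regular;
\item[(II)] $\nu\in\mathcal G$ and $Y(\nu)>L^{-3/5}$.
\end{itemize}

\emph{A dominating process.} Start from $\nu$, with marks, and let the particles branch. At each time $t\ge0$, remove every particle whose position is less than minus its mark. If fewer than $N$ particles remain, add $N$ \emph{immigrants} with mark $0$. They are placed at the point of $[0,h)$ in the current coset, or at $0$ if $h=0$. Call the resulting process $X^+$.

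Removed particles lie to the left of all remaining particles and immigrants, in the weak sense. This is clear if $h=0$. If $h>0$, the former are negative, the latter exceed $-h$, and all lie in one coset. At least $N$ particles are always present afterwards. So the monotone coupling gives $X_t\prec X_t^+$ for all $t$.

Let $B^+$ be obtained from $X^+$ by deleting the particles above $\beta_+$, together with their descendants. It consists of $B^{\beta_+}$ and of descendants of immigrants. Recall that $Ne^{-L}\asymp L^{-3}$. By \eqref{e:mto} and \eqref{e:one}, $\E Y(B_t^+)\le C$ for $t\le T$, and
\begin{equation}\label{e:YT}
\E Y(B_T^+)\le\frac CL\big(Z(\nu)+kY(\nu)\big)+CNe^{-L}\Big(L^2+\frac TL\Big)\le\frac CL.
\end{equation}
A particle at $x$ has on average at most $e^{\mu+x-\beta_+}$ children above $\beta_+$. Hence $\P(B_T^+\ne X_T^+)\le CTe^{-k}$. By \eqref{e:one}, each immigrant contributes at most $Cke^{-L}$ to $\E Z(B_T^+)$.

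\emph{The mean displacement.} Put
\[
W:=Z(B_T^+)+2L^{1/4}Y(B_T^+)+1/L.
\]
We show that
\begin{equation}\label{e:logW}
\E\log W\le(c_0+o(1))\tau.
\end{equation}

In case (I), immigration at time $t$ requires $M_t<N$. For $t\ge T_1$, this has probability $O(L^{-1/3})$, by Proposition~\ref{p:count} and Chebyshev's inequality. The immigrants thus contribute at most
\[
CkL^{-3}(T_1+TL^{-1/3})=o(\tau)
\]
to $\E Z(B^+_T)$. Together with \eqref{e:edge} and \eqref{e:YT}, this gives $W=Z^\circ(B_T^{\beta_+})+W'$, where $W'\ge0$ and $\E W'=o(\tau)$. Since $\log W\le\log(Z^\circ(B_T^{\beta_+})\vee\frac12)+2W'$, Proposition~\ref{p:log} yields \eqref{e:logW}.

In case (II), we allow immigration at all times. By Lemma~\ref{l:strip}(c) and \eqref{e:YT},
\[
\E W\le Z(\nu)+CkY(\nu)+Ck\tau+CL^{-3/4}\le1-\tfrac12L^{1/4}Y(\nu)\le1-\tfrac12L^{-7/20}.
\]
As $\tau=o(L^{-7/20})$, Jensen's inequality gives \eqref{e:logW}.

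\emph{Restarting.} In both cases $\E W\le C$. So the event $E:=\{B_T^+=X_T^+,\ W\le e^k\}$ satisfies $\P(E^c)\le L^{-90}$.

On $E$, set $A:=\log W$ and $\nu':=\Theta_{-A}X_T^+$. Then $|A|\le k\le L^{1/4}$. Since $w$ is $1$-Lipschitz,
\[
Z(\nu')+L^{1/4}Y(\nu')\le e^{-A}\big(Z(X_T^+)+(|A|+L^{1/4})Y(X_T^+)\big)\le1.
\]
So $\nu'\in\mathcal G$.

On $E^c$, set $A:=L+T\Delta$ and $\nu':=N\delta_0$. Then $X_T\prec\Theta_A\nu'$ by \eqref{e:crude}. Both $L+T\Delta$ and $\log W$ have $L^2$-norm $O(TL)$. By the Cauchy--Schwarz inequality, $\E A=\E\log W+o(\tau)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:main}]
Start from $X_0=N\delta_0$. Apply Proposition~\ref{p:lower} on successive blocks, using the Markov property and translation invariance. This gives $X_{jT}\prec\Theta_{A_1+\dots+A_j}\nu_j$ with $\nu_j\in\mathcal G$. Therefore
\[
\E\max X_{jT}\le L+j(c_0+o(1))\tau,
\]
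where the $o(1)$ does not depend on $j$. Letting $j\to\infty$ gives $V_N\le\pi^2\sigma^2(c_0+o(1))L^{-3}$. By \eqref{e:V} and $\chi(p)=\pi^2\sigma^2/(2t^*)$,
\[
v(p)-v_N(p)\ge\chi(p)\Big(\frac1{L^2}-\frac{2c_0+o(1)}{L^3}\Big)=\frac{\chi(p)}{(L+c_0+o(1))^2}.
\]
Here $L=\log N+3\log\log N-\log\kappa+\eta+o(1)$, and $\eta>0$ is arbitrary.
\end{proof}

\section{The upper bound}\label{s:upper}

Fix $\eta>0$, and now choose $L$ so that $N_L=e^{-\eta}N$. There is an integer $N'\le N$, of order $e^{L/2}/L$, such that $\nu_*:=N'\delta_{L/2}$ is regular.

\begin{prop}\label{p:upper}
Let $\nu\prec X_0$ with $\nu$ regular. On an enlarged probability space, there are a random regular $\nu'$ and a random real $A$ such that $\Theta_A\nu'\prec X_T$ and $\E A\ge(c_0+o(1))\tau$, uniformly in $X_0$ and $\nu$.
\end{prop}

\begin{proof}
Write $B=B^{\beta_-}$ and $\tilde B=\tilde B^{\beta_-}$, both started from $\nu$. Let $X_0^-:=B_0$. Let $X^-_{t+1}$ consist of the $N$ rightmost children of $X_t^-$ that belong to $B_{t+1}$, or of all of them if there are fewer. We say that the other children in $B_{t+1}$ are \emph{discarded}. The monotone coupling gives $X_t^-\prec X_t$.

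Let $E_1$ be the event that $B_t([k,\infty))\le N$ for all $t\le T$. Since $\E B_t([k,\infty))\le e^{L-k}\E Y(B_t)\le Ce^{L-k}$, we have $\P(E_1^c)\le CTL^3e^{-k}$. On $E_1$, only particles below $k$ are discarded. So on $E_1$ we have $\tilde B_T\subset X_T^-$, and
\begin{equation}\label{e:loss}
Z^\circ(B_T)-Z^\circ(X_T^-)\le\mathcal D_1+\mathcal D_2.
\end{equation}
Here $\mathcal D_1$ is the contribution to $Z^\circ(B_T)$ of the particles having an ancestor below $k$ at some time $t\le T_1$. The term $\mathcal D_2$ is the contribution of the descendants of particles discarded at times $t>T_1$.

\emph{Early losses.} By \eqref{e:one}, the descendants of a particle at $x$ contribute on average at most $Ce^{x-L}(w(x)+k)$ to $Z^\circ(B_T)$. For $x<k$ this is at most $Cke^{x-L}$. Summing over times $t\le T_1$, by \eqref{e:mto} and \eqref{e:green} with $m=2k$,
\[
\E\mathcal D_1\le Ck^3\int e^{x-L}\big(1+T_1L^{-3}(w+k)\big)\,d\nu\le Ck^3L^{-3/5}=o(\tau).
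\]

\emph{Late losses.} At a time $t>T_1$, at most $N$ particles are discarded, and none is discarded unless $M_t>N$. A discarded particle at $x$ has $N$ particles of $B_t$ in $[x,\infty)$, so $e^{3x/4}\le M_t'/N$. As $x\ge-h$,
\[
e^x(w(x)+k)\le Cke^{9x/8}\le Ck(M_t'/N)^{3/2}.
\]
Proposition~\ref{p:count} gives $\P(M_t>N)\le CL^{-1/3}$ and $\E(M_t'/N)^2\le C$. By H\"older's inequality,
\[
\E\mathcal D_2\le CkNe^{-L}\sum_{T_1<t\le T}\E\big[(M_t'/N)^{3/2};M_t>N\big]\le Ck\tau L^{-1/12}=o(\tau).
\]

\emph{Restarting.} Let
\[
E:=E_1\cap\{Z^\circ(\tilde B_T)>\tfrac12\}\cap\{Z^\circ(B_T)\le e^{k/2}\}.
\]
By Proposition~\ref{p:log} and Markov's inequality, $\P(E^c)\le L^{-30}$.

On $E$, set $A:=\log Z^\circ(X_T^-)-2k/K$, so that $|A|\le k$. Restrict $X_T^-$ to $[2K,L-2K]$ and translate it by $-A$. On this interval $w\ge K$, so $w(x-A)\ge(1-k/K)w(x)$. The new population therefore has $Z\ge e^{2k/K}(1-k/K)\ge1$.

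It is carried by $[K,L-K]$, so each of its particles contributes at most $Le^{-K}$ to $Z$. Delete particles one at a time until $Z\le1+1/L$, and call the result $\nu'$. Then $Z(\nu')\ge1$ and $Y(\nu')\le2Z(\nu')/K$. Thus $\nu'$ is regular, and $\Theta_A\nu'\prec X_T$. By \eqref{e:loss}, on $E$,
\[
A\ge\log\big(Z^\circ(B_T)\vee\tfrac12\big)-2(\mathcal D_1+\mathcal D_2)-2k/K.
\]

On $E^c$, set $\nu':=\nu_*$ and $A:=-T\Delta-L/2$. Since $\max X_0\ge\max\nu\ge0$, \eqref{e:crude} gives $\Theta_A\nu'\prec X_T$.

Both $T\Delta+L/2$ and $\log(Z^\circ(B_T)\vee\frac12)$ have $L^2$-norm $O(TL)$, so their expectations on $E^c$ are $o(\tau)$. Since $k/K=o(\tau)$, Proposition~\ref{p:log} completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:main}]
Start from $X_0=N\delta_{L/2}$, so that $\nu_*\prec X_0$, and iterate Proposition~\ref{p:upper}. Every regular population has a particle in $[0,L]$, so $\E\max X_{jT}\ge j(c_0+o(1))\tau$. Hence $V_N\ge\pi^2\sigma^2(c_0+o(1))L^{-3}$, that is,
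\[
v(p)-v_N(p)\le\frac{\chi(p)}{(L+c_0+o(1))^2}.
\]
Here $L=\log N+3\log\log N-\log\kappa-\eta+o(1)$. Letting $\eta\to0$ completes the proof of Theorem~\ref{t:main}.
\end{proof}

\section{Discussion}\label{s:disc}

This section is informal and is not used in the proofs.

\subsection{The terms of the expansion}

Theorem~\ref{t:main} says that the system moves like a front confined to a strip of effective width $L+c_0$. The length $L$ is the distance ahead of the barrier at which one particle has a weight $e^x$ comparable to the weight $\int e^xw\,d\nu$ of the whole population. A population of this weight has about $\kappa e^LL^{-3}$ particles, and the factor $L^{-3}$ produces the term $3\log\log N$.

The constant $c_0$ collects the corrections at both ends of the strip. The term $\Gamma$ is the mean undershoot at the rear barrier, and $b+\gamma$ comes from the branching at the tip. For a Brownian spine one would have $\Gamma=0$ and $\rho=1$, leaving $b+\gamma-\log(2\pi^2)$. A constant of this form appears in the drift of Maillard's L\'evy process \cite[Theorem 1.1]{Mai}.

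\subsection{The lattice case}

On a lattice, selection keeps only a fraction of the particles on the leftmost occupied site. The marks reproduce this partial killing while keeping the families independent. Their net effect on $c(p)$ is the negative term
\[
\E U-\log\E e^U=1-\frac h{e^h-1}-\log\frac h{1-e^{-h}}.
\]
No term oscillating in $N$ appears at this order, because the barrier crosses many lattice cells during each block.

\subsection{Remaining questions}

Our argument gives no rate for the $o(1)$ in Theorem~\ref{t:main}. It also concerns only the velocity of the discrete-time system. The predictions on the long-time diffusion constant and on the genealogy, as well as the continuous-time models, are not treated here.

\begin{thebibliography}{99}

\bibitem{BG} J.~B\'erard and J.-B.~Gou\'er\'e. Brunet-Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} 298 (2010), 323--342. arXiv:0811.2782.

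\bibitem{BG2} J.~B\'erard and J.-B.~Gou\'er\'e. Survival probability of the branching random walk killed below a linear boundary. \emph{Electron. J. Probab.} 16 (2011), 396--418.

\bibitem{BBS} J.~Berestycki, N.~Berestycki and J.~Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} 41 (2013), 527--618.

\bibitem{BK} J.~D. Biggins and A.~E. Kyprianou. Measure change in multitype branching. \emph{Adv. in Appl. Probab.} 36 (2004), 544--581.

\bibitem{Bol} E.~Bolthausen. On a functional central limit theorem for random walks conditioned to stay positive. \emph{Ann. Probab.} 4 (1976), 480--485.

\bibitem{BD} \'E.~Brunet and B.~Derrida. Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} 56 (1997), 2597--2604.

\bibitem{BDMM} \'E.~Brunet, B.~Derrida, A.~H. Mueller and S.~Munier. Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. \emph{Phys. Rev. E} 73 (2006), 056126.

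\bibitem{BIM} D.~Buraczewski, A.~Iksanov and B.~Mallein. On the derivative martingale in a branching random walk. \emph{Ann. Probab.} 49 (2021), 1164--1204. arXiv:2002.05215.

\bibitem{Car} F.~Caravenna. A local limit theorem for random walks conditioned to stay positive. \emph{Probab. Theory Related Fields} 133 (2005), 508--530.

\bibitem{DIM} R.~Durrett, D.~Iglehart and D.~Miller. Weak convergence to Brownian meander and Brownian excursion. \emph{Ann. Probab.} 5 (1977), 117--129.

\bibitem{DL} R.~Durrett and T.~Liggett. Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64 (1983), 275--301.

\bibitem{Fel} W.~Feller. \emph{An introduction to probability theory and its applications}, Vol.~II, second edition. Wiley, 1971.

\bibitem{GHS} N.~Gantert, Y.~Hu and Z.~Shi. Asymptotics for the survival probability in a killed branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011), 111--129.

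\bibitem{Koz} M.~V. Kozlov. On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment. \emph{Theory Probab. Appl.} 21 (1976), 791--804.

\bibitem{Mai} P.~Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. \emph{Probab. Theory Related Fields} 166 (2016), 1061--1173. arXiv:1304.0562.

\bibitem{Mal} B.~Mallein. Branching random walk with selection at critical rate. \emph{Bernoulli} 23 (2017), 1784--1821.

\bibitem{MMQ} C.~Mueller, L.~Mytnik and J.~Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. \emph{Invent. Math.} 184 (2011), 405--453.

\bibitem{Pain} M.~Pain. The near-critical Gibbs measure of the branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 1622--1666. arXiv:1703.09792.

\bibitem{Sto} C.~Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36 (1965), 546--551.

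\end{thebibliography}

\end{document}
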